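# Concordance rigidity of special alternating knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smoothly concordant special alternating knots are Conway mutants. Consequently, prime positive special alternating knots, taken up to mutation, are linearly independent in the smooth concordance group. Each special alternating knot also minimizes crossing number among the alternating knots in its class. We then develop an obstruction in the topological category that detects mutation and reversal. It shows that a large family of these knots, including all odd pretzel knots with parameters at least 3, is linearly independent in the topological concordance group.

## 1. Introduction

An alternating knot is *special* if one checkerboard surface of a reduced alternating diagram is orientable. After mirroring, the diagram is positive. Its *Seifert graph* has a vertex for each Seifert circle and an edge for each crossing. It is a connected, bridgeless, bipartite plane graph. Two knots are *mutants* if, ignoring string orientation, they are related by a sequence of Conway mutations. We write $c(K)$ for the crossing number and $\Sigma(K)$ for the double branched cover.

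McCoy and Park [MP] showed that the diagram of a special alternating knot decides whether its 4-ball crossing number attains the signature bound. We show that the diagram itself is essentially a concordance invariant. This bears on the following conjecture.

**Conjecture** (Stoimenow; see [Bo, Conjecture 1.5]). *Every smooth concordance class contains at most one positive knot.*

### Previous results

Each concordance class contains only finitely many positive knots (Baader–Dehornoy–Liechti [BDL]). Concordant special alternating knots have the same Alexander polynomial (Stoimenow [St]) and isomorphic rational Alexander modules (Boninger [Bo]). For ribbon concordance, see [BG, Bo, GO]. Complete answers were known for torus knots (Litherland [Lit]) and, smoothly, for two-bridge knots (Lisca [Lis]).

Mutants and reverses have been separated in particular examples and families [Na, HKL, Mi]. For instance, Herald, Kirk and Livingston [HKL] showed that the 24 oriented pretzel mutants of $P(3,7,9,11,15)$ are pairwise non-concordant.

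### New results

**Theorem A.** *Let $K$ be a special alternating knot and $J$ an alternating knot. Suppose that they are smoothly concordant, or merely that $\Sigma(K)$ and $\Sigma(J)$ are smoothly rational homology cobordant. Then $c(J)\ge c(K)$, with equality if and only if $J$ is a mutant of $K$. In particular, smoothly concordant special alternating knots are mutants.*

**Corollary B.** *Any set of pairwise non-mutant prime positive special alternating knots is linearly independent in the smooth concordance group. Their double branched covers are linearly independent in the rational homology cobordism group.*

Double branched covers cannot detect mutation or reversal. Our second theorem detects both, and it needs no smoothness.

Call a positive special alternating knot *unplumbed* if it has a Seifert graph that is simple, is 2-connected, and stays connected when the two ends of any edge are deleted. Call it *rigid* if either

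* it has a Seifert graph that is a subdivision of a simple 3-connected graph, or
* it is a pretzel knot $P(p_1,\dots,p_n)$, with $n$ and all $p_i$ odd and at least 3.

Rigid knots are unplumbed, and unplumbed knots are prime. By [SV], asymptotically almost all alternating knots of a fixed genus are rigid, up to mirror image.

**Theorem C.**

1. *Let $K,K'$ be topologically concordant positive special alternating knots. There is a bijection between their unplumbed prime summands under which corresponding summands are mutants and have isomorphic integral Seifert forms. Each rigid summand corresponds to an isotopic oriented knot.*
2. *Hence the rigid knots, as oriented knots, are linearly independent in the topological concordance group.*
3. *A positive knot that is smoothly concordant to an unplumbed knot is a mutant of it. A rigid knot is the only positive knot in its smooth concordance class.*

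For example, the pretzel knots above, one for each cyclic sequence $(p_1,\dots,p_n)$, are linearly independent. In particular, none of Trotter's non-invertible knots $P(p,q,r)$, with $p,q,r\ge3$ odd and distinct [Tr], is topologically concordant to its reverse.

Part (3) proves the conjecture for every class that contains a rigid knot. We do not remove the mutation ambiguity for all special alternating knots.

### Methods

Theorem A starts from the counting argument of [MP, Claim 1]. Theorem C uses a Fox–Milnor formula over a skew field, in the tradition of [COT, CF], together with a factorization of torsion like that of Goda–Sakasai [GS]. There are two main new points. Definiteness of the Seifert form prevents an irreducible sutured torsion from cancelling in that formula (Section 3). For unplumbed knots the sutured torsion is irreducible (Section 4).

## 2. The smooth category

For a connected graph $G$ with oriented edge set $E$, the lattice $\mathbb Z^E$ contains the cut lattice $C(G)$ and the flow lattice $F(G)=H_1(G)$. Each is the orthogonal complement of the other.

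**Lemma 2.1** (cf. [MP, Claim 1]). *Let $G$ be connected and loopless. Suppose that $C(G)$ embeds isometrically in $\mathbb Z^N$ and that no unit vector is orthogonal to the image. Then $N\le |E|$. If $N=|E|$, the embedding extends to an isometry $\mathbb Z^E\to\mathbb Z^N$.*

*Proof.* Let $x_v$ be the image of the cut vector of the vertex $v$. These vectors generate the image, sum to zero, and satisfy $x_v\cdot x_v=\deg v$. In each coordinate their entries sum to zero and are not all zero, so the squares of the entries sum to at least 2. Hence $2N\le\sum_v\deg v=2|E|$.

If equality holds, each coordinate has exactly two nonzero entries, $+1$ and $-1$. The number of coordinates shared by $v\ne w$ is then $-x_v\cdot x_w$, which is the number of edges joining them. So the $x_v$ form an incidence matrix of $G$. ∎

A *2-isomorphism* of graphs is a cycle-preserving bijection of their edges. The next lemma is well known.

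**Lemma 2.2.** *Let $G,G'$ be connected, loopless, bridgeless plane graphs.*

(a) *Every isometry $F(G)\to F(G')$ is induced by a signed bijection of edges, and this bijection is a 2-isomorphism.*

(b) *If $G$ has no cut vertex, then $F(G)$ is not a nontrivial orthogonal sum.*

*Proof.* (a) We have $F(G)=C(G^*)$ for the plane dual $G^*$, and every edge of $G'$ lies on a cycle. Apply Lemma 2.1 to the isometry and to its inverse. The resulting bijection preserves cycles, since these are the minimal supports of nonzero flows.

(b) Suppose a cycle equals $x+y$, where $x,y$ are orthogonal flows. Its entries are $0,\pm1$, so $x_ey_e\le0$ for every edge $e$. Thus $x$ and $y$ have disjoint supports, and one of them is zero. So each cycle lies in one summand. Face boundaries generate $F(G)$, and adjacent faces have nonzero product, so they all lie in the same summand. ∎

Reduced alternating diagrams whose Tait graphs are 2-isomorphic, for the same colouring convention, are mutants [Gr, §1.2].

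Let $K$ be a positive special alternating knot with Seifert graph $G$. Take the double covers of $B^4$ branched along the two pushed-in checkerboard surfaces [GL]. Suitably oriented, they are simply connected 4-manifolds $X_C$ and $X_F$ with intersection forms $C(G)$ and $F(G)$ and boundaries $Y$ and $-Y$. Here $Y=\pm\Sigma(K)$, with a sign independent of $K$. Both lattices have determinant $\det K$, which is odd. The lattice $F(G)$ is even because $G$ is bipartite.

**Proposition 2.3.** *Let $K,K'$ be positive special alternating knots, and let $W$ be a smooth rational homology cobordism from $Y$ to $Y'$. Then $F(G)\cong F(G')$, and $H^2(W;\mathbb Z)\to H^2(Y;\mathbb Z)$ is onto.*

*Proof.* The closed manifold $Z=X_C\cup W\cup X'_F$ is positive definite. Donaldson's theorem [Do] gives a finite-index embedding
$$C(G)\oplus F(G')\subset\mathbb Z^N .$$
Let $m$ be the index of $F(G')$ in $C(G)^\perp$. Then $m^2$ divides $\det K'$, so $m$ is odd. Since $F(G')$ is even, so is $C(G)^\perp$, which therefore contains no unit vector.

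Lemma 2.1 gives $N\le|E(G)|$, that is, $\operatorname{rk}F(G')\le\operatorname{rk}F(G)$. By symmetry the ranks are equal. So $C(G)\subset\mathbb Z^N$ is the standard embedding, and $C(G)^\perp\cong F(G)$. Thus $\det K'=m^2\det K$. By symmetry again, $m=1$.

The standard embedding of $C(G)$ is primitive, so $H^2(Z)\to H^2(X_C)$ is onto. The map $H^2(X_C)\to H^2(Y)$ is onto because $H_1(X_C)=0$. The composite factors through $H^2(W)$. ∎

*Proof of Corollary B.* A linear relation gives two connected sums, drawn from disjoint subsets of the family, whose double covers are rational homology cobordant. Both sums are positive special alternating. By Proposition 2.3 and Lemma 2.2, their Seifert graphs are 2-isomorphic. A 2-isomorphism matches blocks, and the blocks are the Seifert graphs of the prime summands. No two members of the family are mutants, so both sums are empty. ∎

*Proof of Theorem A.* Write $\Lambda(J)$ for the flow lattice of the black Tait graph of a reduced alternating diagram of $J$. If $\bar J$ is the mirror image, then $c(J)=\operatorname{rk}\Lambda(J)+\operatorname{rk}\Lambda(\bar J)$. We use the following theorem of Greene and Owens [GO, Theorem 4].

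> If $W$ is a rational homology cobordism from $\Sigma(K)$ to $\Sigma(J)$, with $K,J$ alternating, and $H^2(W)\to H^2(\Sigma(K))$ is onto, then $\Lambda(J)$ embeds in some $\Lambda(K)\oplus\mathbb Z^m$ so as to meet every cube $x+\{0,1\}^m$.

Such an embedding has index at most $2^m$.

Let $W$ be any rational homology cobordism from $\Sigma(K)$ to $\Sigma(J)$. Apply Proposition 2.3 to its double along $\Sigma(J)$, which is a cobordism from $\Sigma(K)$ to itself. This shows that $W$ satisfies the surjectivity hypothesis.

Applying the quoted theorem to $W$ and to $-W$ gives integers $m,\bar m\ge0$ with $c(J)=c(K)+m+\bar m$. If $c(J)=c(K)$, then $m=0$. So $\Lambda(J)\cong\Lambda(K)$, and the knots are mutants. Conversely, alternating mutants have equal crossing numbers [Gr, Theorem 1.1]. If $J$ is also special, the inequality holds in both directions. ∎

## 3. An obstruction to topological concordance

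### 3.1 The statement

Call a Seifert surface $S$ of an oriented knot $K$ *admissible* if its exterior $M$ is a handlebody and its symmetrized Seifert form is definite. The orientable checkerboard surface of a special alternating knot is admissible, with symmetrized form $\pm F(G)$.

Let $X$ be the knot exterior and $m$ a meridian. Label the push-offs $i_\pm:S\to M$ so that, with $t=[m]$,
$$\pi_1X=\langle \pi_1M,\,t\mid t\,i_-(\gamma)\,t^{-1}=i_+(\gamma),\ \gamma\in\pi_1S\rangle. \tag{1}$$

The Seifert form is nonsingular, so the Alexander module $V_K=H_1(X;\mathbb Q[t^{\pm1}])$ equals $H_1(M;\mathbb Q)$. It contains the lattices
$$H=H_1(M),\qquad L=i_-H_1(S)\cong H_1(S).$$
Extend the Seifert form $\theta(x,y)=\operatorname{lk}(i_-x,y)$ and the intersection form $\omega$ from $L$ to $V_K$. Since $i_+=t\,i_-$ and $\omega$ is unimodular on $L$, we have, with a fixed sign convention for $\omega$,
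$$\theta(tx,y)=\theta(y,x),\qquad \omega(x,y)=\theta((1-t)x,y),\qquad H=(1-t)L. \tag{2}$$
In particular $t$ preserves the definite quadratic form $\theta(x,x)$, so its eigenvalues have modulus 1.

Let $V$ be a finite-dimensional rational vector space with an automorphism $t$. Write $\sigma$ for the induced automorphism of the group ring $\mathbb Z[V]$. Write $a\mapsto\bar a$ for the involution induced by $v\mapsto-v$, and $a(1)$ for the augmentation. The symbol $\doteq$ means equality up to a unit $\pm v$.

The ring $\mathbb Z[V]$ is the directed union of the unique factorization domains $\mathbb Z[\Lambda]$, over full-rank lattices $\Lambda\subset V$. Hence its irreducible elements are prime. The Newton polytope of a product is the Minkowski sum of the Newton polytopes of the factors.

Choose free bases of $\pi_1S$ and $\pi_1M$, and let $J_\pm$ be the Fox Jacobians of $i_\pm$ over $\mathbb Z[H]$. The *sutured torsion* of $S$ is
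$$f=\det J_-\in\mathbb Z[H].$$
It is the torsion of the pair $(M,i_-S)$. We have $f(1)=\pm\det(\theta|_L)\neq0$, and duality gives $\det J_+\doteq\bar f$ [FJR]. Sutured torsion is multiplicative under boundary connected sum.

Call $f$ *strongly irreducible* if

* $f$ is irreducible in $\mathbb Z[V_K]$,
* $|f(1)|>1$, and
* the differences of the exponents of $f$ generate $H$.

**Theorem 3.1.** *Let $K=K_1\#\cdots\#K_r$ and $K'$ be topologically concordant. Suppose that $K'$ has an admissible surface with torsion $f'$. Suppose that the $K_i$ have admissible surfaces, definite of the same sign, with torsions $f_i$.*

*Then there is an isomorphism $\phi:V_K=\bigoplus V_{K_i}\to V_{K'}$ that commutes with $t$, preserves $\theta$, and has the following property. Whenever $f_i$ is strongly irreducible, there is an integer $k$ such that $\phi(\sigma^kf_i)$ or $\phi(\sigma^k\bar f_i)$ divides $f'$ in $\mathbb Z[V_{K'}]$.*

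The proof occupies the rest of this section.

### 3.2 The coefficient system

Let $W$ be the exterior of a locally flat concordance. Its boundary is $X\cup X'$, glued along a torus containing $m$. The module $V_W=H_1(W;\mathbb Q[t^{\pm1}])$ is finite-dimensional. By Milnor duality [M2], the kernel of
$$V_K\oplus V_{K'}\to V_W$$
is a Lagrangian for $\omega\oplus-\omega'$.

This kernel is $t$-invariant and $1-t$ is invertible, so by (2) it is also isotropic for $\theta\oplus-\theta'$. By definiteness it meets each summand trivially. Having half the dimension, it is the graph of an isomorphism. Thus $V_K$ and $V_{K'}$ inject into $V_W$ with the same image. This defines $\phi$, which we now treat as an identification. This step is classical; compare [Bo, §5].

Let $V\subset V_W$ be the sum of the primary components belonging to the irreducible factors of the Alexander polynomial of $K$. It is a direct summand containing $V_K$, and all eigenvalues of $t$ on $V$ have modulus 1. Projection to $V$ gives a homomorphism
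$$\pi_1W\to\Gamma=V\rtimes\langle t\rangle,\qquad m\mapsto t.$$

Let $\mathbb F$ be the fraction field of $\mathbb Z[V]$. Let $\mathcal R=\mathbb F[t^{\pm1}]$ be the skew Laurent ring with $ta=\sigma(a)t$. It is a noncommutative principal ideal domain, and its skew field of fractions $\mathcal D$ is that of $\mathbb Z\Gamma$. The bar extends to an anti-involution of $\mathcal D$ with $\bar t=t^{-1}$.

By (1), the chain complex of $(X,m)$ is given by the square matrix
$$tJ_--J_+=\sigma(J_-)\,(t-T),\qquad T=\sigma(J_-)^{-1}J_+ .$$
Its Dieudonné determinant is the torsion
$$\tau(K)\in\mathcal D^\times_{\rm ab}/\pm\Gamma .$$
For a connected sum the matrix is block diagonal, so $\tau(K)=\prod\tau(K_i)$.

**Lemma 3.2.** *We have $\tau(K')=\tau(K)\,u\bar u$ for some $u\in\mathcal D^\times$.*

*Proof.* The pairs $(W,X)$ and $(W,X')$ are acyclic over $\mathbb Z$. Since $\Gamma$ is poly-(torsion-free abelian), they are acyclic over $\mathcal D$ [COT, Proposition 2.10].

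The group $\Gamma$ is torsion-free and solvable, so $\operatorname{Wh}(\Gamma)=0$ [We]. Torsions modulo $\pm\Gamma$ are therefore homotopy invariants, and may be computed from any finite CW models. Multiplicativity gives
$$\tau(W,X)\,\tau(K)=\tau(W,m)=\tau(W,X')\,\tau(K').$$
Poincaré duality in dimension four gives $\tau(W,X')=\overline{\tau(W,X)}^{\,-1}$ [M1]. Take $u=\tau(W,X)$. ∎

### 3.3 Composition factors are balanced

Let $N$ be a left $\mathcal R$-module of finite dimension over $\mathbb F$. The determinant of the matrix of $t$ in an $\mathbb F$-basis is well defined up to factors $\sigma(a)/a$. Denote it by $\det N$. It is multiplicative in short exact sequences. If $q=q_0+\dots+q_nt^n$ with $q_0q_n\ne0$, the companion matrix gives
$$\det(\mathcal R/\mathcal Rq)=\pm q_0/q_n. \tag{3}$$

Consider any one of our admissible surfaces. Let $\mathcal A$ be the module presented by its matrix $tJ_--J_+$. It has an $\mathbb F$-basis, written as a column $e$, with $te=Te$. Choose a composition series $0=\mathcal A_0\subset\dots\subset\mathcal A_s=\mathcal A$, with simple factors $N_j$.

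**Lemma 3.3.** *There are factorizations $\bar f\doteq\prod a_j$ and $\sigma f\doteq\prod b_j$ in $\mathbb Z[V]$ such that*
$$\det N_j=a_j/b_j\qquad\text{and}\qquad |a_j(1)|=|b_j(1)|.$$

*Proof.* Call a vector over $\mathbb Z[V]$ *primitive* if its entries have no common nonunit factor. Coprime elements of $\mathbb Z[\Lambda]$ stay coprime when $\Lambda$ is enlarged, because the ring extension is finite and free. So every line over $\mathbb F$ contains a primitive vector.

Let $n_j=\dim\mathcal A_j$. Choose a generator $w_j$ of the line $\bigwedge^{n_j}\mathcal A_j\subset\bigwedge^{n_j}\mathcal A$ that is primitive with respect to the basis $e$. Then $tw_j$ generates the same line and is primitive with respect to the basis $te$. Choose a third generator $z_j$, primitive with respect to the basis
$$d=J_+e=\sigma(J_-)\,te.$$
Since $z_j$ has integral coordinates in both of the other bases,
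$$z_j=\alpha_jw_j=\beta_j\,tw_j\qquad\text{with }\alpha_j,\beta_j\in\mathbb Z[V].$$
Thus $\det\mathcal A_j=\alpha_j/\beta_j$. Also $\alpha_s\doteq\bar f$ and $\beta_s\doteq\sigma f$. Put $\alpha_0=\beta_0=1$.

Work in a ring $\mathbb Z[\Lambda]$ containing all these data, and localize at a prime element. Let $D\subset E$ be the modules spanned by $d$ and $e$ over this discrete valuation ring. The valuation of $\alpha_j$ is the length of $(\mathcal A_j\cap E)/(\mathcal A_j\cap D)$, which is nondecreasing in $j$. Hence $\alpha_{j-1}$ divides $\alpha_j$. Likewise $\beta_{j-1}$ divides $\beta_j$. Put $a_j=\alpha_j/\alpha_{j-1}$ and $b_j=\beta_j/\beta_{j-1}$.

It remains to prove that $|\alpha_j(1)|=|\beta_j(1)|$. Both numbers are nonzero, since $f(1)\ne0$. Regard $w_j$ as a row vector in the basis coming from $e$. Then
$$\sigma(w_j)\,\textstyle\bigwedge^{n_j}T=(\alpha_j/\beta_j)\,w_j .$$
The map $v\mapsto\exp v$ embeds $\mathbb Z[V]$ in the power series ring $\prod_k\operatorname{Sym}^kV$, where $\sigma$ acts by $\operatorname{Sym}^kt$. The entries of $T$ and the quotient $\alpha_j/\beta_j$ are power series, because their denominators have nonzero constant term.

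Take the lowest-degree part of the equation. It says that the lowest-degree part of $w_j$, of degree $k$ say, is an eigenvector of
$$\operatorname{Sym}^kt\otimes\textstyle\bigwedge^{n_j}T(1)$$
with eigenvalue $\alpha_j(1)/\beta_j(1)$. The eigenvalues of $T(1)$ are roots of the Alexander polynomial. So all eigenvalues of this operator have modulus 1. ∎

A change of basis $P$ replaces $t-T$ by $\sigma(P)(t-T)P^{-1}$, which has the same Dieudonné determinant. Write $N_j=\mathcal R/\mathcal Rq_j$ with $q_j$ monic. Choose a basis in which $T$ is block triangular, with the companion matrices of the $q_j$ on the diagonal. This shows that the torsion of the knot bounding our surface is
$$\tau=\sigma(f)\,q_1\cdots q_s. \tag{4}$$

### 3.4 A parity invariant

Suppose that $p=f_i$ is strongly irreducible. By considering Newton polytopes, we see that $p$ is also irreducible in $\mathbb Z[V]$, and hence prime.

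For $k\neq0$, the element $\sigma^kp$ is associate to neither $p$ nor $\bar p$. Otherwise $t^kH_i=H_i$, so the eigenvalues of $t$ on $V_{K_i}$ would be algebraic integers. Its characteristic polynomial $\pm\Delta_{K_i}/p(1)$ would then have integer coefficients. This contradicts $\Delta_{K_i}(1)=\pm1$ and $|p(1)|>1$.

For $a\in\mathbb F^\times$ define
$$\nu(a)=\sum_{k\in\mathbb Z}\operatorname{ord}_{\sigma^kp}(a),\qquad\bar\nu(a)=\nu(\bar a).$$
The sum is finite. Indeed, choose a Euclidean metric on $V\otimes\mathbb R$ that is $t$-invariant on $V_{K_i}$. The Newton polytopes of the $\sigma^kp$ then all have the same positive mean width, and mean width is additive under Minkowski sum.

The homomorphisms $\nu$ and $\bar\nu$ are $\sigma$-invariant, so they can be evaluated on $\det N$. For nonzero $u\in\mathcal R$, let $\ell(u)$ be its leading coefficient, and let $N$ run over the composition factors of $\mathcal R/\mathcal Ru$. Define
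$$
\varepsilon(u)=\begin{cases}
\nu(\ell(u))+\sum_N\min\{0,\nu(\det N)\}&\text{if }\bar p\doteq p,\\[3pt]
\sum_N\nu(\det N)\,\bar\nu(\det N)&\text{otherwise.}
\end{cases}
$$
By the Jordan–Hölder theorem, $\varepsilon(uu')=\varepsilon(u)+\varepsilon(u')$. So $\varepsilon$ extends to a homomorphism $\mathcal D^\times\to\mathbb Z$. It vanishes on $\pm\Gamma$.

**Lemma 3.4.** *We have $\varepsilon(\bar u)=\varepsilon(u)$.*

*Proof.* It suffices to treat $u\in\mathcal R$ that is a unit or is irreducible. The same then holds for $\bar u$. Let $u_-$ and $u_+$ be the lowest and highest coefficients of $u$. Up to powers of $\sigma$, those of $\bar u$ are $\overline{u_+}$ and $\overline{u_-}$.

In the first case $\nu=\bar\nu$, and (3) gives $\varepsilon(u)=\min\{\nu(u_-),\nu(u_+)\}$. In the second case $\varepsilon(u)=\nu(u_-/u_+)\,\bar\nu(u_-/u_+)$. Both expressions are unchanged when $u$ is replaced by $\bar u$. ∎

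*Proof of Theorem 3.1.* By Lemmas 3.2 and 3.4,
$$\varepsilon(\tau(K'))\equiv\sum_l\varepsilon(\tau(K_l))\pmod2. \tag{5}$$

Suppose that a surface has $\nu(f)=\bar\nu(f)=0$. Then $\nu$ and $\bar\nu$ vanish on all the $a_j$ and $b_j$ of Lemma 3.3, so $\varepsilon(\tau)=0$ by (4). This applies to $K_l$ for $l\ne i$, because the Newton polytope of $f_l$ lies in $V_{K_l}\otimes\mathbb R$ and $V_{K_l}\cap V_{K_i}=0$.

For $K_i$, exactly one $b_j$ is associate to $\sigma p$, and exactly one $a_j$ is associate to $\bar p$. All the others are units. Since $|a_j(1)|=|b_j(1)|$ and $|p(1)|>1$, the two exceptional factors have the same index $j$. So one composition factor has determinant $\doteq\bar p/\sigma p$, and the others have unit determinant. By (4), $\varepsilon(\tau(K_i))$ equals $1$ in the first case and $-1$ in the second.

By (5), $\varepsilon(\tau(K'))$ is odd. Hence $\nu(f')$ or $\bar\nu(f')$ is nonzero, which is the assertion. ∎

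## 4. Irreducibility of the sutured torsion

For a lattice polytope $P$, let $[P]$ be the sum of the monomials corresponding to its lattice points. Call $P$ *prime* if $[P]$ is an irreducible Laurent polynomial over $\mathbb Z$. Put $[k]_y=1+y+\dots+y^{k-1}$.

Let $G$ be the Seifert graph of a prime special alternating knot. Colour its vertices black and white, and let $R$ be its set of faces. The handlebody $M$ retracts to a graph with two vertices and one edge through each face. This identifies $H$ with the lattice of vectors in $\mathbb Z^R$ whose coordinates sum to zero.

For $A\subset R$, an *$A$-class* is an equivalence class of black vertices under the relation generated by lying on a common face in $A$. Put
$$\mu(A)=\#\{\text{black vertices}\}-\#\{A\text{-classes}\}.$$
This function is submodular. Its base polytope is the *hypertree polytope* [Ka, §§3–4]:
$$B=\Big\{x\in\mathbb R^R:\ \sum_{r\in A}x_r\le\mu(A)\text{ for all }A\subset R,\text{ with equality for }A=R\Big\}.$$

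We use two published facts.

* Exchanging the colours replaces $B$ by a translate of $-B$ (Kálmán's planar duality [Ka]).
* For one of the two colourings, $f\doteq[B]$, after translating $B$ into $H\otimes\mathbb R$. This is the computation of Juhász, Kálmán and Rasmussen [JKR], which rests on Kálmán's determinant formula for $[B]$ [Ka].

**Theorem 4.1.** *The sutured torsion of an unplumbed knot is strongly irreducible.*

### 4.1 Two kinds of prime polytopes

**Lemma 4.2.** *A lattice polygon $P$ whose edge directions are exactly $(1,0)$, $(0,1)$ and $(1,1)$ is prime.*

*Proof.* Suppose that $[P]=gh$ with neither factor a unit. The coefficients of $[P]$ are 1, so neither factor consists of a single term.

Fix an edge, with direction $y$. Expand in rows parallel to it, starting from that edge:
$$[P]=\sum_{j\ge0}c_j(y)z^j,\qquad g=\sum_{j\ge0} g_j(y)z^j,\qquad h=\sum_{j\ge0} h_j(y)z^j.$$
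Each nonzero $c_j$ is associate to some $[k_j]_y$, and consecutive $k_j$ differ by at most 1. Since $P$ is not a parallelogram, there is a first $s$ with $k_s=k_0\pm1$. Then $c_0$ and $c_s$ generate the unit ideal of $\mathbb Z[y^{\pm1}]$.

We claim that $g_0$ or $h_0$ is a unit. They are coprime, since $c_0=g_0h_0$ is squarefree. For $j<s$ we have $c_0\mid c_j$, so induction on the equation $c_j=\sum g_ih_{j-i}$ gives $g_0\mid g_j$ and $h_0\mid h_j$. Hence $c_s$ lies in the ideal $(g_0,h_0)$, which must therefore be the unit ideal.

On the other hand, $g_0h_0$ is associate to the product of the cyclotomic polynomials $\Phi_d$ with $1<d\mid k_0$. Each such $d$ can be joined to $k_0$ by successively multiplying by primes. If neither $g_0$ nor $h_0$ is a unit, some $\Phi_d$ divides one of them and $\Phi_{d\ell}$ divides the other, with $\ell$ prime. These have a common nonzero root in characteristic $\ell$. This contradiction proves the claim.

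So the Newton polytopes of $g$ and $h$ have no outward edge normal in common. Neither is a segment, since the corresponding factor would divide both $c_0$ and $c_s$ for a parallel edge. Only six normals are available, so the two polytopes are opposite triangles. We may take them to be
$$\operatorname{conv}\{(0,0),(a,0),(a,a)\}\quad\text{and}\quad\operatorname{conv}\{(0,0),(0,b),(b,b)\}.$$
By the claim, after a common change of sign, all boundary coefficients of $g$ and $h$ equal 1. The coefficient of $gh$ at $(1,1)$ is then 3, a contradiction. ∎

**Lemma 4.3.** *Let $y_1,\dots,y_n$, with $n\ge3$, generate a lattice subject only to $\sum y_i=0$. For integers $b_i\ge1$, the zonotope $P=\sum b_i[0,y_i]$ is prime.*

*Proof.* The case $n=3$ follows from Lemma 4.2, so let $n\ge4$. Every lattice point of $P$ is uniquely of the form $\sum m_iy_i$, with integers $0\le m_i\le b_i$ and $\min m_i=0$. In multiplicative notation, where $\prod y_i=1$, this gives
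$$[P]=\prod_i[b_i+1]_{y_i}-\prod_i[b_i]_{y_i}. \tag{6}$$

Suppose that $[P]=gh$ with neither factor a unit. All 2-faces of $P$ are parallelograms, and any two parallel edges are joined by a chain of 2-faces containing that direction. So all edges parallel to $y_i$ split in the same way between the Newton polytopes of $g$ and $h$. We can therefore choose $i\neq j$ such that the edges parallel to $y_i$ contribute to $g$ and those parallel to $y_j$ contribute to $h$.

Choose two further indices $k,l$. Grade by $\deg y_k=1$, $\deg y_l=-1$, and $\deg y_m=0$ otherwise. The top-degree part of $[P]$ is
$$y_k^{b_k}\prod_{m\ne k,l}[b_m+1]_{y_m},$$
a product of polynomials in independent variables. So the top part of $g$ vanishes when $y_i$ is some root $\zeta$ of $[b_i+1]$. The top part of $h$ vanishes when $y_j$ is some root $\zeta'$ of $[b_j+1]$.

Evaluate at $y_i=\zeta$, $y_j=\zeta'$, and $y_m=1$ for $m\ne i,j,l$. Both top parts vanish, so the part of $gh$ of degree $b_k-1$ vanishes too. By (6) its value is $-\prod_{m\ne k,l}[b_m]_{y_m}$, which is nonzero. ∎

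### 4.2 The hypertree polytope

**Proposition 4.4.** *For an unplumbed knot, $B$ is prime.*

*Proof.* We recall the standard description of the faces of a base polytope [Fu]. Let $A,T\subset R$ be disjoint. Take a linear functional whose coefficients are equal on $T$, distinct and larger on $A$, and distinct and smaller elsewhere. It is maximized on a face that is a translate of the base polytope $B(T|A)$ of the function
$$T'\mapsto\mu(A\cup T')-\mu(A),\qquad T'\subset T.$$

Every edge of $B$ arises in this way with $T=\{r,s\}$. It is parallel to $e_r-e_s$ and has lattice length
$$d(rs|A)=\mu(A\cup r)+\mu(A\cup s)-\mu(A\cup r\cup s)-\mu(A).$$
If exactly $k$ of the $A$-classes meet both $r$ and $s$, then $d(rs|A)=\max\{0,k-1\}$. We call $(rs|A)$ an *edge* when $d(rs|A)>0$, that is, when at least two $A$-classes meet both faces.

Suppose that $[B]=gh$. The Newton polytopes of $g$ and $h$ are Minkowski summands of $B$, so they too are base polytopes of submodular functions. Their edge lengths satisfy $d=d_g+d_h$. Say that $g$ *owns* an edge if $d_h=0$ on it, and similarly for $h$. We will show that one factor owns every edge. The other factor is then a unit.

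We use two rules.

(a) If $B(T|A)$ is prime, then one factor owns all of its edges.

(b) For distinct $r,s,u\notin A$, the polygon $B(\{r,s,u\}|A)$ either has three edge directions or is a possibly degenerate parallelogram. In the first case it is prime, by Lemma 4.2. In the second case $d_h(rs|A)=d_h(rs|A\cup u)$, and likewise for $g$. Consequently, if $(rs|A)$ and $(rs|A\cup u)$ are both edges, a factor that owns one also owns the other.

For a vertex $v$ of $G$, let $T_v$ be the set of faces containing it, and put $A_v=R\setminus T_v$.

**Step 1: edges of $G$.** Let $vw$ be an edge of $G$, with $v$ black, lying between the faces $r$ and $s$. Then $T_v\cap T_w=\{r,s\}$. Indeed, an arc from $v$ to $w$ in a third face would form a closed curve with $vw$. As $G$ is simple, there would be vertices on both sides of this curve, and deleting $v,w$ would disconnect $G$.

Suppose that $T_w\setminus\{r,s\}\subset A\subset A_v$. Then $\{v\}$ is an $A$-class meeting $r$ and $s$. The other neighbours of $w$ lie in a second $A$-class, which also meets both. So $(rs|A)$ is an edge for all such $A$. By (b), a factor that owns one of
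$$(rs\,|\,A_v),\qquad (rs\,|\,T_w\setminus\{r,s\})$$
owns the other.

**Step 2: vertices of $G$.** For black $v$, let $\mathcal E_v$ be the set of edges of the form $(rs|A_v)$. Regard $\mathcal E_v$ as a graph with vertex set $T_v$. For $T\subset T_v$, the definition of $\mu$ gives
$$B(T|A_v)=\sum_\kappa\operatorname{conv}\{e_r: r\in T\text{ meets }\kappa\}, \tag{7}$$
where $\kappa$ runs over the $A_v$-classes other than $\{v\}$ that meet a face in $T$.

Let $T$ span an induced cycle of $\mathcal E_v$. If $|T|=3$, then (7) is prime by Lemma 4.2. If $|T|\ge4$, each $\kappa$ meets either one face of $T$ or two consecutive faces, and every consecutive pair occurs. Then (7) is prime by Lemma 4.3. In either case one factor owns all edges of the cycle.

If $\deg v\ge3$, Step 1 shows that $\mathcal E_v$ has a Hamiltonian cycle, so it is 2-connected. Any two of its edges lie on a cycle. Splitting along chords, we can join them by a chain of induced cycles in which consecutive cycles share an edge. Hence one factor owns all of $\mathcal E_v$. If $\deg v=2$, then $\mathcal E_v$ is a single edge.

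For white $w$, let $\mathcal E_w$ be the set of edges $(rs|T_w\setminus\{r,s\})$ with $r,s\in T_w$. Exchanging the colours reflects $B$, and replaces $(rs|A)$ by $(rs|R\setminus(A\cup r\cup s))$. So the same conclusions hold for $\mathcal E_w$.

The rank of $H_1(G)$ is even, so $G$ is not a cycle and has a vertex of degree at least 3. By Step 1 and the connectedness of $G$, a single factor owns every $\mathcal E_v$. Call it $g$.

**Step 3: faces sharing a black vertex.** Let $(rs|A)$ be an edge such that $r$ and $s$ share a black vertex $v$. Some $A$-class $\kappa$ not containing $v$ meets both faces.

Remove the elements of $T_v$ from $A$, one at a time. This does not change $\kappa$, and at the end $\{v\}$ is a class. Then add the missing elements of $A_v$, one at a time. Throughout, the class of $v$ and the class containing $\kappa$ are distinct, and both meet $r$ and $s$. We arrive at an edge of $\mathcal E_v$. By (b), $g$ owns $(rs|A)$.

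**Step 4: the remaining edges.** Suppose that $d_h(rs|A)>0$, with $A$ minimal. By Step 3, $r$ and $s$ share no black vertex. Some $A$-class meets both, so some $u\in A$ shares a black vertex with $r$.

By minimality, $d_h(rs|A\setminus u)=0$. By (b), the polygon $B(\{r,s,u\}|A\setminus u)$ has three edge directions and is prime, so $h$ owns all of its edges. But one of them is parallel to $e_r-e_u$, and $g$ owns that edge by Step 3. This contradiction completes the proof. ∎

### 4.3 Fractional exponents

**Lemma 4.5.** *Let $f\in\mathbb Z[H]$ be the sutured torsion of any prime special alternating knot. Let $q$ be an irreducible factor of $f$ in $\mathbb Z[\frac1nH]$ whose Newton polytope has dimension at least 2. Then $q\in\mathbb Z[H]$, up to a unit.*

*Proof.* The irreducible factors of $q$ over $\mathbb C$ are Galois conjugate, so their Newton polytopes also have dimension at least 2. It therefore suffices to prove the corresponding statement for an irreducible factor $q\in\mathbb C[\frac1nH]$.

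The Newton polytope of $q$ is a summand of $B$. So it has two edges parallel to independent vectors $y_1,y_2$ of the form $e_r-e_s$. Two such vectors extend to a basis of $H$. Hence the character group of $\frac1nH/H$ is generated by characters $\chi$ that are trivial on $y_1/n$ or on $y_2/n$.

Twisting by such a $\chi$ fixes $f$, so $q^\chi$ is also an irreducible factor of $f$. Along the corresponding edge, $q$ and $q^\chi$ have the same edge polynomial up to a scalar. If they were not associate, $qq^\chi$ would divide $f$, and some edge polynomial of $f$ would have a repeated factor. But each edge polynomial of $f$ is associate to some $[k]_y$, which is squarefree in $\mathbb C[y^{\pm1/n}]$.

So $q^\chi$ is a scalar multiple of $q$ for every $\chi$. This means that the exponents of $q$ lie in a single coset of $H$. ∎

*Proof of Theorem 4.1.* By Step 1, $B$ has an edge parallel to $e_r-e_s$ whenever $r$ and $s$ are adjacent faces. These vectors generate $H$. Also $|f(1)|$ is the number of lattice points of $B$, which exceeds 1.

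By Proposition 4.4, $f$ is irreducible in $\mathbb Z[H]$, and $\dim B\ge2$. Let $q$ be an irreducible factor of $f$ in $\mathbb Z[\frac1nH]$. The norm of $q$ down to $\mathbb Z[H]$ is a nonunit dividing a power of $f$, so it is associate to a positive power of $f$. Hence the Newton polytope of $q$ has dimension at least 2. By Lemma 4.5, $q\doteq f$. This holds for all $n$, so $f$ is irreducible in $\mathbb Z[V_K]$. ∎

## 5. Proof of Theorem C

**Lemma 5.1.** *Let $K$ be rigid and $K'$ positive special alternating. If their checkerboard Seifert surfaces $S,S'$ have isomorphic integral Seifert forms, then $K$ and $K'$ are isotopic as oriented knots.*

*Proof.* An isomorphism $\psi$ of Seifert forms is an isometry $F(G)\to F(G')$ that also preserves the intersection form $\omega$. By Lemma 2.2 it is induced by a 2-isomorphism.

By Whitney's theorem [Wh], $G'$ is obtained from $G$ by twists along two-vertex cuts. Call a path joining vertices of degree at least 3, with all interior vertices of degree 2, a *branch*. For both types of rigid graph, a twist only reorders the edges along branches. So there is a graph isomorphism $\alpha:G\to G'$ that induces the same bijection of branches as $\psi$.

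The map $\alpha_*^{-1}\psi$ multiplies the flow through each branch by a sign. Any two branches lie on a common cycle, so these signs agree. Thus $\psi=\pm\alpha_*$, and $\alpha_*$ preserves $\omega$.

We claim that $\alpha$ may be taken to extend to a homeomorphism of $S^2$. For a subdivided 3-connected graph, this is Whitney's uniqueness of the plane embedding.

For a pretzel knot, $G$ consists of two poles of opposite colours joined by branches $\beta_1,\dots,\beta_n$. Here we colour the vertices by the orientations of their Seifert circles. The automorphism that exchanges the poles and reverses each branch acts by $-1$ on $F(G)$, so we may assume that $\alpha$ preserves colours. For distinct $i,j,k$ we have
$$\omega(\beta_i-\beta_j,\ \beta_i-\beta_k)=\pm1,$$
and the sign records the cyclic order of these three branches at the black pole. Hence $\alpha$ preserves the cyclic order of the branches. This proves the claim.

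Extend the homeomorphism of $S^2$ to an orientation-preserving homeomorphism of $S^3$, exchanging the two sides of $S^2$ if necessary. Both diagrams are positive, so it can be chosen to carry $S$ to $S'$. It preserves the nonzero form $\omega$, so it preserves the orientations of the surfaces, and hence those of the knots. ∎

*Proof of Theorem C.* (1) Write $K=\#K_i$ and $K'=\#K'_j$, where the prime summands correspond to the blocks of the Seifert graphs. Then $f'=\prod f'_j$. Identify $V_K$ with $V_{K'}$ using Theorem 3.1.

Let $K_i$ be unplumbed. By Theorems 4.1 and 3.1, for some $k$ one of the primes $\sigma^kf_i$, $\sigma^k\bar f_i$ divides $f'$. It therefore divides some $f'_j$. Its Newton polytope is then a summand of that of $f'_j$, so up to a unit it lies in $\mathbb Z[\frac1nH'_j]$ for some $n$. By Lemma 4.5 it lies in $\mathbb Z[H'_j]$, up to a unit. Taking differences of exponents gives $t^kH_i\subset H'_j$. By (2),
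$$t^kL_i\subset L'_j.$$

The form $\omega$ is unimodular on $t^kL_i$, so there is an $\omega$-orthogonal splitting $L'_j=t^kL_i\oplus L''$. The span of $t^kL_i$ is the $t$-invariant subspace $V_{K_i}$. By (2), the splitting is therefore orthogonal for $\theta$, in both orders. Lemma 2.2(b) forces $L''=0$.

Thus $t^k$ is an isomorphism between the integral Seifert forms of $K_i$ and $K'_j$, and $V_{K_i}=V_{K'_j}$. By Lemma 2.2(a), the two Seifert graphs are 2-isomorphic, so the knots are mutants.

Being unplumbed means that $G$ is simple and that $G$ and all its one-edge contractions are 2-connected. This is invariant under 2-isomorphism, so $K'_j$ is unplumbed. The same argument applies with $K$ and $K'$ exchanged, using the same concordance. So the relation $V_{K_i}=V_{K'_j}$ is a bijection between the unplumbed summands. For rigid summands, apply Lemma 5.1.

(2) A linear relation among rigid knots gives two concordant connected sums with no oriented summand in common. By (1), both sums are empty.

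(3) Let $K$ be unplumbed, and let $K'$ be a positive knot smoothly concordant to it. Apply Seifert's algorithm to a reduced positive diagram of $K'$. The resulting surface $S'$ has handlebody exterior and realizes the smooth 4-genus of $K'$ [Ru]. That 4-genus equals the 4-genus of $K$, which is half the absolute value of their common signature. So $S'$ is admissible.

The surface $S'$ is an iterated Murasugi sum of special alternating surfaces $S'_j$, one for each block of its Seifert graph [Cr]. Each has $b_1(S'_j)\ge1$, and these numbers sum to $b_1(S')$.

For a Murasugi sum of two surfaces, replace the summing disc by the complementary disc in the summing sphere. The new surface cuts the exterior into the exteriors of the two summands, each with a product attached. By multiplicativity and excision, $f'$ is therefore the product of the images of the sutured torsions of the $S'_j$. The $j$th factor has Newton polytope of dimension at most $b_1(S'_j)$.

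By Theorems 3.1 and 4.1, $f'$ has a prime factor whose Newton polytope has dimension $b_1(S')$. So there is only one block. The positive diagram of $K'$ then has no separating Seifert circle, and is therefore special alternating. Now apply (1). ∎
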